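# Defect concentration and Arrhenius relaxation in molecular random tilings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Garrahan, Stannard, Blunt and Beton modelled a molecular rhombus tiling by the adsorption and desorption of tiles. Their simulations gave a defect concentration $c_{\rm eq}\approx e^{-3/T}$ and a relaxation time $\tau\propto e^{6.6/T}$. We prove that at low temperature $c_{\rm eq}$ equals $e^{-20/(7T)}$ up to constant factors, so defects do not form an ideal gas. We also prove that $\tau$ lies between constant multiples of $T^{-1}e^{41/(7T)}$ and $e^{7/T}$, which excludes super-Arrhenius growth. The main step is a proof that the free energy of the honeycomb monomer–dimer model exceeds its close-packed value by an amount of order $z^{8/7}$ at small monomer fugacity $z$.

## Introduction

On graphite, molecules of p-terphenyl-3,5,3′,5′-tetracarboxylic acid form a hydrogen-bonded layer in which each molecule acts as a rhombus. The result is a random tiling with a few triangular vacancies [1]. Garrahan et al. [2] proposed that such a layer relaxes like a glass, through the activated motion of these defects. They fitted $c_{\rm eq}\approx e^{-3/T}$, which they compared with independent defects of energy 3, and $\tau\propto e^{\Delta/T}$ with $\Delta\approx6.6$. Later simulations treated the growth of the layer [3].

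Vacancies are the monomers of a monomer–dimer system, which has no known exact solution in two dimensions. Gaunt's series analysis [4] suggests that their density vanishes as $z^{8/7}$ on planar bipartite lattices. The same power follows by scaling from the $r^{-1/2}$ correlation of two monomers in a perfect covering [5, 6]. Rigorous results have been weaker. The free energy is analytic for $z>0$ [7], correlations then decay exponentially [8], and the density is $O(z)$ [9]. Recent work on near-critical dimers [10] perturbs the edge weights and does not admit monomers. We know of no earlier proof of the exponent $8/7$, and of no rigorous bound on $\tau$ for the model of Ref. [2].

Here we prove this exponent for the honeycomb lattice, carry it over to the interacting tiles, and use it to bound the relaxation time. The upper bound on the free energy combines the Heilmann–Lieb theorem [7], Csikvári's inequality for double covers [11], and a lattice version of the Szegő-type bound that Lenard used for impenetrable bosons [12]. The lower bound uses reflection positivity [13, 14] in several lattice directions, as Frank and Lieb did for graphene [15]. We add a band-doubling argument that turns these reflections into a two-dimensional chessboard estimate.

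## Model

Sites are the unit triangles of the triangular lattice, and they form a honeycomb graph. We work on a torus $G=G_{L,M}$ with $2M$ horizontal rows of $2L$ sites, so $N=4LM$. Consecutive rows are mirror images. A tile covers two adjacent sites, and each edge shared by two tiles has energy $-1$. Put $\beta=1/T$. An empty pair of adjacent sites is filled at rate 1, and a tile with $k$ neighbouring tiles is removed at rate $e^{-\beta k}$.

Suppose there are $m$ vacant sites and $B$ adjacent pairs of vacant sites. The tiles have $2(N-m)$ edges, of which $3m-2B$ face a vacancy. Up to a constant, the energy is therefore $E=\frac52m-B$. The equilibrium measure is

$$\pi\propto z^m e^{\beta B},\qquad z=e^{-5\beta/2}. \tag{1}$$

The torus is vertex-transitive, and $c_{\rm eq}$ is the probability that a given site is vacant.

Fix a site $o$. Let $F$ be the coordinate vector in $\mathbb R^4$ that records whether $o$ is vacant or covered by a tile of one of the three orientations. Put $\bar F=F-\pi(F)$. The autocorrelation function of Ref. [2] is

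$$C(t)=\langle\bar F,e^{t\mathcal L}\bar F\rangle/\|\bar F\|^2,$$

where $\mathcal L$ is the generator and the inner product is that of $L^2(\pi)$. For $0<\epsilon<1$, let $\tau_\epsilon$ be the first time at which $C(t)\le\epsilon$. The Dirichlet form is

$$\mathcal E(g)=-\langle g,\mathcal Lg\rangle=\sum_{\eta,e}\pi(\eta)\,|g(\eta+e)-g(\eta)|^2, \tag{2}$$

where $e$ runs over the tiles that can be added to the configuration $\eta$.

Dropping the factor $e^{\beta B}$ in (1) gives the monomer–dimer model. We write $Z_z$ for its partition function and $f(z)=\lim N^{-1}\log Z_z(G)$.

The symbols $\lesssim$, $\gtrsim$ and $\asymp$ hide absolute constants. Statements about $\pi$ hold for small $T$ and for all $L,M$ above a threshold that depends on $T$.

## Results

**Theorem 1.** $c_{\rm eq}\asymp e^{-20/(7T)}$.

**Theorem 2.** For each $\epsilon\in(0,1)$ there are $a_\epsilon,b_\epsilon>0$ such that, for small enough $T$,

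$$a_\epsilon\,T^{-1}e^{41/(7T)}\le\tau_\epsilon\le b_\epsilon\,e^{7/T}.$$

Both rest on the following result, which we prove first.

**Theorem 3.** For $0<z\le1$, $\;\delta(z):=f(z)-f(0)\asymp z^{8/7}$.

### Transfer matrices

On each horizontal lattice line, record the set $X\subset\mathbb Z_L$ of unit segments straddled by a tile. Let $V_z(X,Y)$ be the partition function of one row after removing the triangles based on $X$ in its lower line and on $Y$ in its upper line. Let $\sigma_x^+$ and $\sigma_x^-$ add and remove the element $x$. Put $\Sigma^\pm=\sum_x\sigma_x^\pm$ and $V=V_0$. Then

$$Z_z(G)=\operatorname{tr}(V_zV_z^{\mathsf T})^M,\qquad V_z=e^{z\Sigma^-}Ve^{z\Sigma^+}. \tag{3}$$

Deleting sites from a row multiplies its matrix by operators $\sigma^-_x$ on the left and $\sigma^+_y$ on the right. This cannot increase its norm.

Let $v_k$ be the norm of the corresponding matrix for an open row of $k$ sites, with $v_0=1$. All entries are nonnegative and $v_1\ge1$. Separating matchings according to whether they use a given bond gives

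$$v_kv_l\le v_{k+l}\le v_kv_l+v_{k-1}v_{l-1}\le2v_kv_l,\qquad v_{2L}\le\|V_z\|\le2v_{2L}.$$

Hence the limit $f(z)$ exists as $L,M\to\infty$, and

$$\tfrac12e^{kf(z)}\le v_k\le e^{kf(z)}. \tag{4}$$

The matrix $V$ conserves $|X|$ and has the standard free-fermion form [16]. The $\ell=L-|X|$ remaining segments are non-colliding walkers with steps $\pm\frac12$. On this sector $V$ is the $\ell$-th exterior power of a normal matrix with eigenvalues $1+e^{ik}$, where $e^{ikL}=(-1)^{\ell-1}$. Its largest singular value is simple and equals

$$\lambda_\ell=\prod_{j=1}^{\ell}2\cos\frac{\pi(2j-1-\ell)}{2L}.$$

Until Theorem 3 is proved, take $L=3n$ large. Since $\lambda_{\ell+2}/\lambda_\ell=4\cos^2[\pi(\ell+1)/2L]$, the maximum over even $\ell$ is attained only at $2n$, and that over odd $\ell$ at $2n\pm1$. Put $\Lambda=\lambda_{2n}$. The Euler–Maclaurin formula for the midpoint rule, applied to $\log(2\cos\frac k2)$, gives

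$$\log\Lambda=2Lf(0)+O(L^{-1}),\qquad \log\frac{\lambda_{2n\pm1}}\Lambda=-\frac{\sqrt3\,\pi}{4L}+O(L^{-2}), \tag{5}$$

with $f(0)=\frac1{4\pi}\int_{-2\pi/3}^{2\pi/3}\log(2\cos\frac k2)\,dk$. Thus $\Lambda=\|V\|$ is a simple singular value.

Identify $\mathbb Z_L$ with the $L$-th roots of unity, and let $\Delta(X)$ be the Vandermonde determinant. The unit vector satisfying $V\Omega=V^{\mathsf T}\Omega=\Lambda\Omega$ is the Fermi sea

$$\Omega(X)=L^{-n/2}|\Delta(X)|,\qquad |X|=n.$$

### Upper bound on the free energy

**Lemma 1.** For $|x|\le L/2$, $\;\gamma_L(x):=\langle\Omega,\sigma_x^+\sigma_0^-\Omega\rangle\lesssim(1+|x|)^{-1/2}$.

*Proof.* With $\alpha=e^{2\pi ix/L}$,

$$\gamma_L(x)=L^{-n}\sum_{|Y|=n-1}|\Delta(Y)|^2\prod_{\zeta\in Y}|1-\zeta|\,|1-\bar\alpha\zeta|. \tag{6}$$

Write $(1-\zeta)^{1/2}=1-\sum_{k\ge1}a_k\zeta^k$. The $a_k$ are positive, decreasing and $O(k^{-3/2})$. Let $P$ be the truncation of this series at degree $n$. On the closed unit disc,

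$$|P|\ge P(1)=4^{-n}\binom{2n}{n}\ge\frac1{2\sqrt n}.$$

On the circle, summation by parts gives $|P(\zeta)-(1-\zeta)^{1/2}|\le2a_{n+1}/|1-\zeta|$. At $\zeta=e^{2\pi ij/L}$ with $0<|j|\le L/2$, it follows that

$$|1-\zeta|\le\big(1+O(|j|^{-3/2})\big)|P(\zeta)|^2.$$

Here we use the second estimate for large $|j|$ and the first for bounded $|j|$. The error factors have a bounded product over $j$. So, at the cost of a constant, we may replace the weight in (6) by $W(\zeta)=|P(\zeta)P(\bar\alpha\zeta)|^2$.

The Cauchy–Binet formula then gives

$$\gamma_L(x)\lesssim L^{-1}\det\Big[L^{-1}\sum_{\zeta^L=1}W(\zeta)\zeta^{j-k}\Big]_{j,k=0}^{n-2}.$$

Each summand is a trigonometric polynomial of degree at most $3n-2<L$, so its average over the roots equals its average over the circle. The determinant is thus the ordinary Toeplitz determinant $D_{n-1}(W)$.

Write $-\log P=\sum_{k\ge1}p_k\zeta^k$. Comparing coefficients with $-\frac12\log(1-\zeta)$ shows that $0\le p_k\le1/2k$, with equality on the right for $k\le n$. Also

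$$\sum_{k>n}p_k=-\log P(1)-\sum_{k\le n}\frac1{2k}\le\log2.$$

Since $\log W$ has mean zero, Szegő's inequality gives $D_{k+1}(W)\ge D_k(W)$. So $D_{n-1}(W)$ is at most the limit given by the strong Szegő theorem [17]:

$$\log D_{n-1}(W)\le\sum_{k\ge1}kp_k^2|1+\alpha^k|^2\le\sum_{k\le n}\frac{1+\cos(2\pi kx/L)}{2k}+2\log2.$$

The right side is at most $\frac12\log L+\frac12\log\frac L{1+|x|}+O(1)$. ∎

Lemma 1 gives $\|\Sigma^-\Omega\|^2\lesssim L^{3/2}$. The commutator of $\Sigma^+$ and $\Sigma^-$ gives $\|\Sigma^+\Omega\|^2=\|\Sigma^-\Omega\|^2+L-2n\lesssim L^{3/2}$.

The zeros of $Z_z(G)$ are purely imaginary [7]. Hence $Z_z/Z_0=\prod_i(1+z^2/y_i^2)$ with real $y_i$, and

$$Z_z/Z_0\le\exp(z^2Z^{(2)}/Z_0),$$

where $Z^{(2)}$ is the coefficient of $z^2$.

By (3), $Z^{(2)}$ is a sum of traces with one insertion of $\Sigma^+$ and one of $\Sigma^-$. At least one of the two stretches of rows between the insertions lies outside the dominant sector. At fixed $L$, the terms divided by $Z_0$ therefore decay exponentially in the separation of the insertions, uniformly in $M$. Dominated convergence and (5) give

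$$\limsup_{M\to\infty}\frac{Z^{(2)}}{2MZ_0}\le\big(\|\Sigma^+\Omega\|^2+\|\Sigma^-\Omega\|^2\big)\sum_{t\ge0}\Big(\frac{\max_\pm\lambda_{2n\pm1}}\Lambda\Big)^t\lesssim L^{5/2}.$$

So the cylinder free energy $f_L(z)=(2L)^{-1}\log\|V_z\|$ satisfies $f_L(z)-f_L(0)\lesssim z^2L^{3/2}$.

Next, $G_{2L,M}$ is a double cover of the bipartite graph $G_{L,M}$. Therefore $Z_z(G_{2L,M})\le Z_z(G_{L,M})^2$ [11]. Indeed, a matching of the cover projects to double edges, paths and even cycles. Each path or cycle has at most two lifts, and it has exactly two in a pair of disjoint copies of $G_{L,M}$.

Iterating gives $f(z)\le f_L(z)$. With (5),

$$\delta(z)\lesssim L^{-2}+z^2L^{3/2}.$$

Choosing $L\asymp z^{-4/7}$ proves the upper bound in Theorem 3.

### Lower bound on the free energy

For a finite set $S$ of sites in the plane, define

$$\omega_L(S)=\Big\langle\Omega,\prod_t(V_t^S/\Lambda)\,\Omega\Big\rangle.$$

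The product runs over a stack of rows containing $S$, and $V_t^S$ is $V$ or $V^{\mathsf T}$ with the sites of $S$ in row $t$ deleted. We have $0\le\omega_L\le1$. It vanishes unless $S$ has equally many upward and downward triangles.

**Lemma 2.**

(a) The limit $\omega(S)=\lim_L\omega_L(S)$ exists and is invariant under all lattice symmetries.

(b) Let $\theta$ be the reflection in any line of the triangular lattice. Then $\omega(\theta S\cup S')$ is a positive semidefinite kernel on the finite sets lying on one side of that line.

(c) Take two triangles based on one lattice line, on opposite sides of it and $x$ segments apart. Their correlation $\omega$ is asymptotic to a positive constant times $x^{-1/2}$.

*Proof.* (a) Assume $S$ is balanced. Take a finite cylinder $Y$ whose two boundary states consist of every third segment. As its ends recede, $Z_0(Y\setminus S)/Z_0(Y)\to\omega_L(S)$.

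The graph $Y$ is planar. Its faces are hexagons, apart from two end faces of length $2L+2n=8n$. Kasteleyn's condition [18] is thus met by the bipartite adjacency matrix $K$ with signs reversed across a vertical seam, which we keep away from $S$. A cycle of length $2k$ enclosing $j$ sites has sign $(-1)^{k+1+j}$.

Pair the sites of $S$, join faces adjacent to them by dual paths, and reverse the signs of the crossed edges. This cancels the contribution of $S$ to $j$, so all perfect matchings of $Y\setminus S$ acquire the same sign. Replace the rows and columns indexed by $S$ by unit vectors, and call the resulting matrix $K+K'$. Then

$$Z_0(Y\setminus S)/Z_0(Y)=|\det(1+K'K^{-1})|, \tag{7}$$

where $K'$ has finite support and does not depend on $Y$.

Each entry of $K^{-1}$ is bounded in modulus by a two-monomer ratio, whose limit is at most 1. So every limit point of $K^{-1}$, as the ends recede, is a bounded inverse of $K$ on the infinite cylinder. The symbol $1+e^{ik}+e^{iq}$ vanishes only if $k=\pm2\pi/3$, which the condition $e^{ikL}=-1$ excludes. The bounded inverse is therefore unique and is given by Fourier transformation.

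After the $q$ integration, each entry is a Riemann sum in $k$ of a bounded, piecewise continuous function. As $L\to\infty$ it converges to the coupling function of the plane [18]. This is the unique inverse of the adjacency matrix that vanishes at infinity, so it has all lattice symmetries. Equation (7) now gives (a).

(b) For a horizontal line, mirror rows have transposed matrices. Hence $\omega_L(\theta S\cup S')$ is a Gram matrix. The other directions follow from (a).

(c) By (a) we may take the line horizontal, and then the correlation is $\lim_L\gamma_L(x)$. The Jordan–Wigner transformation and Wick's theorem [19] express this as $\frac12|D_x(\varphi)|$. Here $\varphi(e^{ik})=e^{ik}$ for $|k|<\pi/3$, and $\varphi(e^{ik})=-e^{ik}$ on the rest of the circle.

Up to a unimodular constant, $\varphi$ is a Fisher–Hartwig symbol with two pure jumps, each of parameter $\frac12$. Ehrhardt's theorem [17, Theorem 1.1] applies, since the parameters differ by less than 1 and are not nonzero integers. It gives

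$$|D_x(\varphi)|\sim3^{1/4}\,\mathsf G(\tfrac12)^2\,\mathsf G(\tfrac32)^2\,x^{-1/2},$$

where $\mathsf G$ is Barnes' function. ∎

For a finite set $D$, put

$$\Phi(D)=\sum_{S\subset D}z^{|S|}\omega(S)\ge1.$$

This is the relative partition function when monomers are allowed only in $D$. It inherits properties (a) and (b).

Suppose monomers are allowed in a subset $A$ of a row, made of $j\ge1$ intervals. Cut the $2j$ bonds at the ends of these intervals. By (4), the row matrix has norm at most $4^je^{|A|\delta+2Lf(0)}$, while $\Lambda\ge\frac12e^{2Lf(0)}$. If $D$ consists of $j(D)$ horizontal intervals, it follows that

$$\Phi(D)\le8^{j(D)}e^{|D|\delta}. \tag{8}$$

The next lemma removes the boundary factor, which would otherwise swamp the term of interest.

**Lemma 3.** If each horizontal row meets $D$ in an interval or not at all, then $\Phi(D)\le e^{|D|\delta}$.

*Proof.* Let $A$ be a finite subset of a row, and let $U$ be a finite set above that row. Form a band of $2k$ rows by reflecting $A$ repeatedly downwards. Place $U$ above the band and the mirror image of $U$ below it. Let $q_k$ be the value of $\Phi$ on the resulting set.

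Apply Cauchy–Schwarz at the line one row above the middle. This gives $q_k^2\le q_{k-1}q_{k+1}$, and so $q_1/q_0\le\lim_kq_k^{1/k}$. Define

$$\nu(A)=\sup_U\lim_{k\to\infty}\frac{\log q_k}{2k}.$$

By (8), $0\le\nu(A)\le|A|\delta+j(A)\log8$.

Now let $D'$ be any finite set, with rows $A_1,\dots,A_h$, and let $\theta$ be the reflection in its bottom line. Cauchy–Schwarz against the empty set gives $\Phi(D')^2\le\Phi(D'\cup\theta D')$. Using $q_1\le e^{2\nu(A)}q_0$ to remove the two central rows repeatedly, we obtain

$$\log\Phi(D')\le\sum_i\nu(A_i). \tag{9}$$

By rotation invariance, (9) also holds for rows inclined at $60^\circ$.

Let $\nu_w$ be the maximum of $\nu(A)$ over intervals of $w$ sites. For such an $A$, the band consists of the triangles whose centres have one of $w$ consecutive horizontal coordinates in $\frac12\mathbb Z$. Along an inclined row this coordinate increases alternately by $0$ and $\frac12$. An inclined row thus meets the infinite band in an interval of exactly $2w$ sites.

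Apply (9), with inclined rows, to the set defining $q_k$. At most $k$ rows contribute such an interval. The other rows that meet the set are bounded in number and in size, independently of $k$. Hence $\log q_k\le k\nu_{2w}+O(1)$, which gives $\nu_w\le\frac12\nu_{2w}$. Therefore

$$\nu_w\le2^{-i}\nu_{2^iw}\le w\delta+2^{-i}\log8\qquad\text{for all }i.$$

So $\nu_w\le w\delta$, and (9) proves the lemma. ∎

It remains to pass from correlations along a line to a sum over an area. Take an inclined lattice line and a horizontal one, with reflection $\theta$. Number the segments of the inclined line from the crossing point. Let $I$ be the triangles on one side of segments $0,\dots,r-1$. Let $J$ be the triangles on the other side of segments $-2r,\dots,-r-1$.

For large $r$, Lemma 2(c) and (b) give

$$r^3\lesssim\Big(\sum_{I\times J}\omega\Big)^2\le\Big(\sum_{I\times\theta I}\omega\Big)\Big(\sum_{J\times\theta J}\omega\Big),$$

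where the sums are of two-site correlations. One of the last two factors is thus $\gtrsim r^{3/2}$. The sets $I$ and $\theta I$ run in different directions, so all displacements between them are distinct. The same holds for $J$ and $\theta J$. By symmetry, for every site $u$,

$$\sum_{|v-u|\le5r}\omega(\{u,v\})\gtrsim r^{3/2}.$$

Let $D$ be a disc of radius $10r$. Keeping only the two-monomer terms gives $\Phi(D)\ge1+az^2r^{7/2}$, with an absolute constant $a>0$. By Lemma 3,

$$\delta(z)\gtrsim r^{-2}\log(1+az^2r^{7/2}).$$

Choosing $r\asymp z^{-4/7}$ completes the proof of Theorem 3. ∎

### Equilibrium concentration of defects

We now restore the interaction. A *cluster* is a connected component of the vacant set. A cluster $S$ has energy $E(S)=\frac52|S|-B(S)$. The honeycomb graph has degree 3 and girth 6. So $E(S)=4$ for two sites, $E(S)=\frac{11}2$ for three, and

$$E(S)\ge\max(7,|S|)\qquad\text{for }|S|\ge4. \tag{10}$$

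The number of connected sets of $s$ sites containing a given site grows at most exponentially in $s$. Write $\mathcal Z_y=\sum y^me^{\beta B}$.

**Lemma 4.** For every $S$, $y>0$ and $\beta\ge0$, $\;\mathcal Z_y(G\setminus S)\le\mathcal Z_y(G)$.

*Proof.* On each edge joining two rows, expand the interaction as $1+(e^\beta-1)\mathbf 1\{\text{both ends vacant}\}$. The edge then has three states: idle, covered by a tile, or carrying the second term. Assign a factor $\sqrt{e^\beta-1}$ to each end in the third state. This gives $\mathcal Z_y(G)=\operatorname{tr}(\tilde V\tilde V^{\mathsf T})^M$ for a row matrix $\tilde V$.

A deleted site appears covered within its own row, while its edge appears idle to the adjacent row. Deletion therefore multiplies $\tilde V$ by contractions. Hölder's inequality for the Schatten norm of order $2M$ proves the claim. ∎

This gives the first of the following bounds:

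$$\pi(S\text{ is a cluster})\le e^{-\beta E(S)},\qquad \pi(S\text{ is a cluster})\le e^{-3\beta}c_{\rm eq}\ \text{ if }|S|=3. \tag{11}$$

For the second, add a specified tile to $S$. This lowers the energy by 3 and leaves a specified site vacant.

*Proof of Theorem 1.* Let $y\le ez$. Sum first over the clusters of two or more sites, and bound the remaining sum by Lemma 4 with $\beta=0$. This yields

$$Z_y(G)\le\mathcal Z_y(G)\le Z_y(G)\prod_{S\text{ connected},\,|S|\ge2}\big(1+y^{|S|}e^{\beta B(S)}\big)\le Z_y(G)\,e^{O(Ne^{-4\beta})}.$$

Since $e^{-4\beta}=z^{8/5}$, the function $p(y)=N^{-1}\log\mathcal Z_y$ equals $f(y)+O(z^{8/5})$ on large tori. It is convex in $\log y$, with derivative $c_{\rm eq}$ at $y=z$. For any $\kappa>1$,

$$\frac{p(z)-p(z/\kappa)}{\log\kappa}\le c_{\rm eq}\le p(ez)-p(z).$$

Take $\kappa$ to be a large constant. Theorem 3 then gives $c_{\rm eq}\asymp z^{8/7}=e^{-20\beta/7}$. ∎

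### Relaxation time

We use the following facts about perfect tilings [20, 21]. The largest entropy per site of a translation-invariant measure is $f(0)$. It is attained by a unique measure $\mu$, which gives each orientation probability $\frac13$. This measure is uniform in any finite region given the tiles outside, and it has a trivial tail $\sigma$-algebra.

**Lemma 5.** As $T\to0$, $\pi$ converges locally to $\mu$. In particular, $\|\bar F\|^2\to\frac23$.

*Proof.* By Theorem 1, any limit point is a translation-invariant measure on perfect tilings. Since $E\ge0$, the entropy of $\pi$ is at least $\log\mathcal Z_z\ge N(f(0)-o(1))$. By Shearer's inequality, the same bound per site holds for its marginal on any fixed box of unit cells. The limit point therefore has entropy at least $f(0)$, and so equals $\mu$. ∎

*Proof of the lower bound in Theorem 2.* The spectral theorem gives $0\le1-e^{t\mathcal L}\le\min(1,-t\mathcal L)$. For any function $g$, it follows that

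$$\|\bar F\|^2\,(1-C(t))\le2\|F-g\|^2+2t\,\mathcal E(g). \tag{12}$$

We choose $g$ so that it ignores the removal and immediate replacement of a tile, and changes little when a defect hops. Let $\hat\eta$ be $\eta$ with every two-site cluster filled. With $d(u)$ the graph distance from $o$ and $R=e^{\beta/2}$, set

$$\psi(u)=\min\Big\{1,\frac{\log^+(d(u)/2)}{\log R}\Big\},\qquad g(\eta)=F(\hat\eta)\min_{u\text{ vacant in }\hat\eta}\psi(u).$$

An empty minimum is 1. Then $g=F$ unless some vacancy has $d\le2R$, so

$$\|F-g\|^2\lesssim R^2c_{\rm eq}\lesssim e^{-13\beta/7}.$$

Now classify the terms of (2) by the cluster $S$ that receives the tile.

- If $|S|=2$, then $\hat\eta$ does not change, and neither does $g$.
- If $|S|=3$ and $o\in S$, then $g=0$ before and after the move.
- If $|S|=3$ and $o\notin S$, then $F(\hat\eta)$ does not change and one site of $S$ stays vacant. So $g$ changes by at most the oscillation of $\psi$ on $S$. This is $O(1/(d\log R))$ at distance $d$, and zero beyond $2R+2$. By (11), these terms total $O(c_{\rm eq}e^{-3\beta}/\log R)$.
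- If $|S|\ge4$, then $g$ changes only if $S$ has a site with $d\le2R$. By (10) and (11), these terms total $O(R^2e^{-7\beta})$.

By Theorem 1,

$$\mathcal E(g)\lesssim Te^{-41\beta/7}+e^{-6\beta}\lesssim Te^{-41\beta/7}.$$

Equation (12) and Lemma 5 now give

$$1-C(t)\lesssim e^{-13\beta/7}+t\,Te^{-41\beta/7},$$

which proves the lower bound. ∎

*Proof of the upper bound in Theorem 2.* Fix a hexagonal region $H$ around $o$. Among configurations with no vacancy in $H$, call two equivalent if they differ only in tiles contained in $H$. Put every other configuration in a class of its own. The measure $\pi$ is uniform on each class. Let $\Pi$ denote averaging over classes.

The tiles contained in $H$ cover a region without holes. Its tilings are connected by flips of three tiles in a unit hexagon [22]. Label the six sites of such a hexagon cyclically. A flip can be performed in six moves:

$$\text{remove }12,\quad\text{remove }34,\quad\text{add }23,\quad\text{remove }56,\quad\text{add }45,\quad\text{add }61.$$

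The intermediate energies exceed the initial one by at most $4,7,5,7,4$. Each move thus has weight in (2) at least $e^{-7\beta}$ times the probability of the initial configuration.

The size of a class, and the number of flips that use a given move, are bounded in terms of $H$. Cauchy–Schwarz along paths of flips therefore gives

$$\|g-\Pi g\|^2\le b_H\,e^{7\beta}\,\mathcal E(g)$$

for all $g$, with $b_H$ independent of $T$, $L$ and $M$.

Apply this to $g=e^{t\mathcal L}\bar F$, for which $\|g\|\le\|\bar F\|$ and $\mathcal E(g)\le\|\bar F\|^2/2t$. Since $\langle\bar F,g\rangle=\langle\Pi\bar F,g\rangle+\langle\bar F,g-\Pi g\rangle$, we get

$$C(t)\le\frac{\|\Pi\bar F\|}{\|\bar F\|}+\Big(\frac{b_He^{7\beta}}{2t}\Big)^{1/2}. \tag{13}$$

The function $\Pi F$ is local. By Lemma 5, $\|\Pi\bar F\|^2$ tends, as $T\to0$, to the variance under $\mu$ of the conditional mean of $F$ given the tiles not contained in $H$. By tail triviality and backward martingale convergence, this variance tends to zero as $H$ grows.

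Choose $H$ so that the first term in (13) is below $\epsilon/2$ for small $T$. Then $t=2b_He^{7\beta}/\epsilon^2$ gives $C(t)\le\epsilon$. ∎

## Discussion

The activation energy of the defect concentration is $20/7\approx2.86$. It is close to the fitted value 3, but it has a different origin. An isolated defect costs energy $5/2$, and the entropic interaction between defects multiplies this by $8/7$. The ratio $c_{\rm eq}/e^{-3/T}$ diverges as $T\to0$.

Theorem 2 confirms that the tiling is a strong glass former, in the sense that $T\log\tau_\epsilon$ stays bounded. All its limit points lie in $[41/7,7]$, an interval that contains the measured value 6.6. With the hopping rate $\Gamma=e^{-3/T}$, the lower bound reads $\tau_\epsilon\,c_{\rm eq}\Gamma\ge{\rm const}/T$. This establishes, as a lower bound, the logarithmic slowing that Ref. [2] anticipated for diffusing defects. It does so without any assumption on how defects move.

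We have not determined $\Delta$ within this interval, nor shown that $\Delta<7$. The decay after a quench and the four-point susceptibility $\chi_4$ also remain open.

The following estimate is heuristic. If a defect needs $r^{d_w}$ hops to explore a distance $r$, then $\tau\sim\Gamma^{-1}c_{\rm eq}^{-d_w/2}$, so $\Delta=3+10d_w/7$. The measured $\Delta$ corresponds to $d_w\approx2.5$. One would then expect $\chi_4$ to grow as $t^{4/d_w}\approx t^{1.6}$ and to peak at $c_{\rm eq}^{-1}\sim\tau^{0.43}$. Ref. [2] reports the exponents 1.6 and 0.4, and anomalous monomer motion has been seen in worm algorithms for dimers [23]. Proving that defects are subdiffusive is the natural next step.
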